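# Chaos for the nonlinear Klein–Gordon equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation
$$u_{tt}-u_{xx}+mu+g(u)=0,\qquad t\in\mathbb R,\ x\in\mathbb T,\tag{$*$}$$
where $m>0$ and $g=O(u^3)$ is odd and analytic. We prove that, unless $(*)$ is the linear, the sine-Gordon or the sinh-Gordon equation, it has compact invariant sets of positive topological entropy, filled with smooth solutions of arbitrarily small amplitude. If $g'''(0)\ne0$, as for the $\phi^4$ equation, such sets lie on almost every positive energy level. No value of the mass is excluded. The proof combines a Birkhoff normal form at a double six-wave resonance with a KAM theorem which treats exponentially many approximate solutions at once.

## 1. Introduction

### 1.1. The Klein–Gordon equation and chaos for PDEs

Consider
$$u_{tt}-u_{xx}+mu+g(u)=0,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1.1}$$
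where $m>0$, $g=G'$, and $G=O(u^4)$ is even and real analytic near $0$. We use functions which are odd in $x$, so (1.1) also describes a string with fixed ends. Writing $\int$ for the mean over $\mathbb T$, the energy is
$$\int \tfrac12(u_t^2+u_x^2+mu^2)+G(u).$$
The class (1.1) contains three classical integrable equations:
$$mu+g(u)=mu,\qquad \frac mb\sin bu,\qquad \frac mb\sinh bu.\tag{1.2}$$
We show that all its other members are chaotic.

Eliasson, Grébert and Kuksin [EGK] treat the beam equation as a model for the Klein–Gordon equation. They find unstable KAM tori near the origin, and relate them to the physicists' expectation that small solutions of multidimensional Hamiltonian PDEs are chaotic. To pass from unstable tori to chaos one has to control irregular solutions for all time. Earlier work on this question falls into three groups.

a) *Regular solutions.* Equation (1.1) has many quasi-periodic solutions [K, W, BK, P]. For typical $m$ its small smooth solutions are stable for very long times [Ba]. For infinite-dimensional tori without external parameters, in the Schrödinger case, see [BGR].

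b) *Chaotic solutions.* Horseshoes are known for damped and forced equations, beginning with [HM1]. Damping makes all directions hyperbolic. The closest conservative result is due to Giuliani, Guardia, Martin and Pasquali [GGMP]; see also [BGGH]. They construct horseshoes for truncated normal forms of the massless wave and beam equations on $\mathbb T^2$, and true solutions which follow them for a finite time. As they point out, the elliptic directions stand in the way of persistence for all time.

c) *Rigidity.* The equations (1.2) are singled out by their higher symmetries [ZS] and, formally, by the absence of particle production [Do]. These properties do not tell us how the solutions of the other equations behave.

We know of no published proof of positive entropy for an equation of the form (1.1).

### 1.2. The equation in scaled complex variables

From now on (1.1) is not one of the equations (1.2). Write $G=\sum_{i\ge\kappa}G_iu^{2i}$ with $G_\kappa\neq0$. For a large integer $N$ put
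$$\mu=\frac m{N^2},\qquad \eta=\begin{cases}\mu^{1/2},&\kappa=2,\\ \mu^{1/(2\kappa)},&\kappa\ge3,\end{cases}\qquad \varepsilon=\mu\eta^{2\kappa-2}.$$
The substitution $u=\eta\,w(Nt,Nx)$ gives
$$w_{tt}-w_{xx}+\mu w+F'(w)=0,\qquad F(w)=\frac\varepsilon m\sum_{i\ge\kappa}G_i\eta^{2(i-\kappa)}w^{2i}.$$
Let $\lambda_j=\sqrt{j^2+\mu}$ and
$$w=\sum_{j\ge1}\lambda_j^{-1/2}(z_j^++z_j^-)\sin jx,\qquad w_t=\mathrm i\sum_{j\ge1}\lambda_j^{1/2}(z_j^+-z_j^-)\sin jx .$$
A vector $z$ is *real* if $z^-=\overline{z^+}$. With $I_j=z_j^+z_j^-$, the equation becomes
$$\dot z=X(z),\qquad X_j^\sigma=\mathrm i\sigma\frac{\partial H}{\partial z_j^{-\sigma}},\qquad H=\sum\lambda_jI_j+\int F(w).\tag{1.3}$$
The energy of $u$ is $(N\eta)^2H$, which equals $mH$ if $\kappa=2$. Expanding in $\eta^2$, we get
$$H=H_0+\varepsilon(P_0+\eta^2P_1+\dots),\qquad H_0=\sum\Big(j+\frac\mu{2j}\Big)I_j,\tag{1.4}$$
where the $P_i$ are polynomials and
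$$P_0=\frac{G_\kappa}m\int w^{2\kappa}\Big|_{\mu=0}-\mathbf 1_{\kappa=2}\sum\frac{I_j}{8j^3}.$$

### 1.3. The Birkhoff normal form

We excite seven modes which satisfy two six-wave resonances of $H_0$ and, up to a high order, no independent ones. The normal form on these modes contains two coupled pendula. A conservation law of the sinh-Gordon equation shows that their strength is given by the first Taylor coefficient at which $G$ departs from (1.2). As in [GGMP], Melnikov's method then gives a transversal homoclinic orbit. Two delayed copies of this orbit are approximate solutions of (1.3) with almost identical ends. We call them *letters*.

### 1.4. The KAM theorem

Every word in these letters is again an approximate solution. We close it up periodically and correct it by Newton's method. Different words receive different corrections, so they can no longer be joined with the improved accuracy.

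However, the end of a corrected word of length $T$, together with its linearised flow, is described to this accuracy by $O(T^{3/4})$ bits. The number of words is exponential in $T$. By the pigeonhole principle, a subfamily with almost the same entropy has matching ends. It becomes the next alphabet.

Nested concatenation of blocks is classical in symbolic dynamics [Gr]. Our Newton step uses adapted frames, as in [LGJV], and counterterms in the manner of Moser and Herman. The matrices we use are an analytic variant of the Töplitz–Lipschitz matrices of [EK].

### 1.5. Small amplitude chaotic solutions

A *chaotic set* is a compact subset of $C^\infty(\mathbb T)^2$, consisting of odd pairs $(u,u_t)$, which is invariant under (1.1) for all $t\in\mathbb R$ and on which the time-one map has positive topological entropy.

**Theorem 1.1.** *Let $m>0$ and suppose that (1.1) is not one of the equations (1.2). Then for every $\epsilon_0>0$ it has a chaotic set on which $\sup|u|<\epsilon_0$.*

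**Theorem 1.2.** *If in addition $g'''(0)\ne0$, then for almost every $E>0$ these sets can be chosen in the energy level $E$. In particular, every neighbourhood of the origin in $H^1\times L^2$ contains a chaotic set.*

**Remark 1.3.**

1) Both theorems apply to $u_{tt}-\Delta u+mu\pm u^3=0$ on $\mathbb T^d$, for all $m>0$ and $d\ge1$. It suffices to take functions of $x_1$.

2) By the variational principle, a chaotic set carries an ergodic measure of positive entropy. Flows $z_j\mapsto e^{\mathrm i\omega_j(I)t}z_j$ have no such measure. So no continuous change of variables brings (1.1) to this form.

3) The theorems say nothing about typical solutions, and the sets are not small in high Sobolev norms. We do not treat the beam equation, or nonlinearities which are not odd.

**Structure of the text.** Part I fixes the functional setting. Parts II and III contain the normal form and the KAM theorem, and can be read independently. Part IV combines them.

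**Notation.** For integer vectors, $|k|=\sum|k_j|$. The constants $C,c>0$ may change from line to line. A holomorphic map is *real* if it takes real arguments to real values. Its *real part* is the holomorphic extension of the real part of its restriction to real arguments.

## PART I. FUNCTIONAL SETTING

## 2. Matrices and polynomials

### 2.1. Matrices

Indices are pairs $\gamma=(j,\sigma)$ with $j\ge1$, $\sigma=\pm$, and $\|z\|=\sum|z_\gamma|$. A vector has *width* $\le b$ if it vanishes for $j>b$. A matrix has width $\le b$ if it vanishes for $|j-j'|>b$.

Let $M$ have width $\le b$, and let $J\ge2b$. Suppose that each function
$$j\mapsto M_{(j+d,\sigma'),(j,\sigma)},\qquad j>J,$$
extends to a bounded holomorphic function on $\{j\in\mathbb C:|j|>J\}$. The extension is unique. We denote by $|M|_J$ the supremum of the moduli of all entries and all these extensions. For two such matrices,
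$$|MM'|_{J+b}\le Cb\,|M|_J|M'|_J\qquad(J\ge4b).\tag{2.1}$$

Let $\mathsf D=\operatorname{diag}(\sigma j)$. The commutator $[\mathsf D,M]$ has bounded entries exactly when the entries of $M$ with $\sigma\neq\sigma'$ vanish at $j=\infty$. In that case the Schwarz lemma gives
$$|[\mathsf D,M]|_J\le CJ|M|_J .\tag{2.2}$$

### 2.2. The vector field

Write $X=\mathrm i\mathsf Dz+X_1$. Apart from the diagonal matrix $\mathrm i\sigma(\lambda_j-j)$, the entries of $DX_1$ are
$$\pm\tfrac{\mathrm i}2(\lambda_j\lambda_{j'})^{-1/2}\int F''(w)\big(\cos(j-j')x-\cos(j+j')x\big).$$
Fix $\rho>1$, and take $\eta$ so small that the Taylor series of $F$ has absolute sum at most $1$ at radius $4\rho$.

When working at a large *scale* $Z$, we cut this series at degree $\log^2Z$, without changing notation. If $\|z\|,\|z'\|\le\rho$ and both vectors have width $\le b$, then $X_1(z)$ and $DX_1(z)$ have width $\le b\log^2Z$. For $J\ge4b\log^2Z$, the Wiener algebra inequality gives
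$$\begin{gathered}\|X_1(z')-X_1(z)-DX_1(z)(z'-z)\|\le C\|z'-z\|^2,\\ |DX_1(z)|_J\le C,\qquad |DX_1(z')-DX_1(z)|_J\le C\|z'-z\|.\end{gathered}\tag{2.3}$$
The omitted terms are $O(2^{-\log^2Z})$, which is smaller than any power of $1/Z$.

Let $\Omega(z,z')=\sum(z_j^+z_j'^-- z_j^-z_j'^+)$, so that $\Omega(\cdot,X)=-\mathrm i\,dH$. Let $U$ be a smooth map from a torus to vectors of bounded width, and let $\partial,\partial'$ be constant vector fields. Integration by parts gives
$$\operatorname{mean}\ \Omega\big(\partial'U,\ \partial U-\tau X(U)\big)=0\qquad(\tau\in\mathbb C).\tag{2.4}$$

### 2.3. Regular polynomials

A tensor with indices $\gamma_1,\dots,\gamma_n$ is *regular* if the following hold.

- It is bounded.
- It vanishes unless $\pm j_1\pm\dots\pm j_n=0$ for some choice of signs.
- If two indices are $(j,\sigma)$ and $(j+d,\sigma')$, and everything except $j$ is fixed, then for large $j$ it agrees with a function holomorphic at $j=\infty$.

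A polynomial function or map is regular if its coefficient tensors are. The $P_i$ in (1.4) are regular.

Contracting two regular tensors over one index gives a regular tensor. Indeed, the contracted index takes boundedly many values. In the third condition it either stays bounded or equals $j+d'$ with $d'$ bounded. So Poisson brackets and compositions preserve regularity. At a point of finite width, the differential of a regular map has finite width, and has finite norm $|\cdot|_J$ for large $J$.

## PART II. A RESONANT BIRKHOFF NORMAL FORM

## 3. Resonances and twist

### 3.1. The excited modes

The *harmonic* of a monomial $\prod (z_j^+)^{n_j^+}(z_j^-)^{n_j^-}$ is $k=n^+-n^-$. Put $\pi_r(k)=\sum k_jj^r$. The corresponding divisor for $H_0$ is
$$\pi_1(k)+\tfrac\mu2\pi_{-1}(k).$$

Consider the binary forms $\mathsf a=2x_1+x_2$, $\mathsf b=x_1+2x_2$ and
$$a_i=\mathsf a\,x_1^ix_2^{2-i},\qquad b_i=\mathsf b\,x_1^ix_2^{2-i},\qquad i=0,1,2.$$
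We evaluate them at $(x_1,x_2)=(M+1,M)$, where $M$ is a large integer. With a still larger integer $a_*$, let
$$\mathcal A=\{a_0,a_1,a_2,b_0,b_1,b_2,a_*\}.$$
The other modes are called *external*. In this ordering of $\mathcal A$, put
$$\nu_1=(2,1,0,-1,-2,0,0),\qquad \nu_2=(0,2,1,0,-1,-2,0),\qquad \mathcal R=\mathbb Z\nu_1+\mathbb Z\nu_2 .$$
The nonzero elements of $\mathcal R$ other than $\pm\nu_1,\pm\nu_2$ have length at least $8$.

**Proposition 3.1.** *The functions $\pi_0,\pi_1,\pi_{-1}$ vanish on $\mathcal R$. Given $K$, there are arbitrarily large $M$ such that the following hold for all large $a_*$ and all $|k|\le K$.*

*(i) If $k$ is supported by $\mathcal A$, and $\pi_1(k)=0$ or $\pi_{-1}(k)=0$, then $k\in\mathcal R$.*

*(ii) If $\sum_{j\notin\mathcal A}|k_j|\le2$ and $\pi_1(k)=\pi_{-1}(k)=0$, then $k\in\mathcal R$.*

*(iii) If $0\neq k\in\mathcal R$, then $\pi_3(k)\ne0$.*

*Proof.* For a form $f$ let $f^*(x_1,x_2)=f(x_2,x_1)$. Then
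$$a_ia_i^*=b_ib_i^*=D:=\mathsf a\mathsf b\,x_1^2x_2^2.$$
So if $k$ is supported by the first six modes, we have
$$\pi_1(k)=f_k,\qquad \pi_{-1}(k)=f_k^*/D,$$
where $f_k$ is an integral cubic form. Since $\mathsf a,\mathsf b$ are primitive and coprime, $f_k\equiv0$ exactly when $k\in\mathcal R$. A nonzero form does not vanish at $(M+1,M)$ for large $M$. This proves the first assertion, and (i) when $k_{a_*}=0$. For large $a_*$, either equation in (i) forces $k_{a_*}=0$.

With $t=x_1/x_2$,
$$\pi_3(r_1\nu_1+r_2\nu_2)=x_2^9(r_1+r_2t^3)\big[(2+t^3)(1+2t)^3-(1+2t^3)(2+t)^3\big].$$
This is a nonzero form, which gives (iii).

*Proof of (ii) when $k_{a_*}=0$.* Suppose the external part of $k$ has length two. Then there are integers $x,y$ with $|x|,|y|\notin\mathcal A$ such that
$$x+y=f\ne0,\qquad xy=Df/f^*,$$
where $f$ belongs to a finite list of cubic forms. If $Df/f^*$ is not a polynomial in $M$, its values are not integers for large $M$. So assume it is a polynomial.

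Write $f=f_1f_2$, where $f_1$ collects the factors $x_1,x_2,\mathsf a,\mathsf b$. Then $f_2^*$ divides $f_2$ as a form. Here we use that the factor $x_1-x_2$, which evaluates to $1$, occurs equally often in both. Thus $f_2^*=\pm f_2$, and
$$Df/f^*=\pm x_1^ix_2^{4-i}\mathsf a^l\mathsf b^{2-l},\qquad 0\le i\le4,\quad 0\le l\le2.$$

The numbers $x,y$ are the roots of $t^2-ft+Df/f^*\in\mathbb Z[M][t]$. By Hilbert's irreducibility theorem [L, Ch. 9], finitely many irreducible polynomials of $\mathbb Q(M)[t]$ stay irreducible for infinitely many common positive integers $M$. We take such an $M$. It remains to consider the case $x,y\in\mathbb Z[M]$.

The product $xy$ has degree $6$ and the sum has degree at most $3$, so both are cubic. Their leading coefficients have product $\pm9$. The sum of these coefficients is divisible by $3$, because every $a_i,b_i$ has leading coefficient $3$. So both equal $\pm3$. Each of $x,y$ therefore contains exactly one factor $\mathsf a$ or $\mathsf b$. Thus $|x|,|y|\in\mathcal A$, a contradiction.

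If the external part has length one, then $x=f$ and $ff^*\equiv D$. The leading coefficient of $f$ is again $\pm3$, and we get the same contradiction.

*Proof of (ii) when $k_{a_*}=r\ne0$.* Suppose there are solutions with $a_*\to\infty$. We may assume that $r$ and the part $k'$ of $k$ on the first six modes are fixed. At least one external index tends to infinity.

If all of them do, then $\pi_{-1}(k')=0$, so $k'\in\mathcal R$. With two external indices we get $x+y=ra_*$ and $xy=a_*^2$. Then $r^2-4$ is a square, so $x=y=\pm a_*$. With one external index we get $x=ra_*=a_*/r$.

Otherwise we may take $y$ fixed and $|x|\to\infty$. The equation $\pi_{-1}=0$ gives $x=a_*/r$, and then $\pi_1=0$ gives $r=\pm1$.

In every case $|x|=a_*$, which is not external. ∎

### 3.2. The twist

Let $\mathcal Z(I)$ be the part of $P_0$ with harmonic zero. At a point where $I_{a_*}>0$ and the other actions vanish, put
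$$Q=(\partial_{I_a}\partial_{I_{a'}}\mathcal Z)_{a,a'\in\mathcal A},\qquad q_j=(\partial_{I_a}\partial_{I_j}\mathcal Z)_{a\in\mathcal A},\quad j\notin\mathcal A .$$
For $\kappa=2$ these quantities are the same at all points.

**Lemma 3.2.** *Let $K$ be large in terms of $\kappa$.*

*(i) $Q$ is invertible and $q_j=O(1/j)$. There is $C_0\neq0$ such that $Q\nu=C_0(\nu_a/a^2)_{a\in\mathcal A}$ for $\nu\in\mathcal R$. If $\kappa=2$, then also $\langle\nu,q_j\rangle=0$.*

*(ii) Let $k\in\mathbb Z^{\mathcal A}$, and let $\ell$ be an integer vector on the external modes with $1\le|\ell|\le2$. If $k+\sum\ell_jQ^{-1}q_j\in\operatorname{span}_{\mathbb R}\mathcal R$, then $\pi_1(k+\ell)$ and $\pi_{-1}(k+\ell)$ do not both vanish.*

*Proof.* Put $\bar I_j=I_j/j$ and $\Sigma=\sum_{j\ne a_*}\bar I_j$. The mean of $(2\sin x\cos\vartheta)^{2i}$ is $m_i=4^{-i}\binom{2i}i^2$. To second order in the modes $j\neq a_*$, the average of $\int w^{2\kappa}$ is
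$$m_\kappa\bar I_{a_*}^\kappa+\binom{2\kappa}2m_{\kappa-1}\bar I_{a_*}^{\kappa-1}\Sigma+\binom{2\kappa}4m_{\kappa-2}\bar I_{a_*}^{\kappa-2}\Big(3\Sigma^2-\tfrac34\sum_{j\ne a_*}\bar I_j^2\Big),$$
plus contributions from linear relations between the wave numbers. By Proposition 3.1(i), these contributions do not affect $Q$. They affect $q_j$ only if $\kappa\ge3$, and only for finitely many *exceptional* $j$, all at least $a_*/2$.

Hence $\partial_{I_a}\partial_{I_j}\mathcal Z=C_*W_{aj}/(aj)$ with $C_*\neq0$, where for $a,j\ne a_*$
$$W_{a_*a_*}=c_1=\frac{2\kappa-1}{\kappa^2},\qquad W_{a_*j}=1,\qquad W_{aj}=c_2(4-\delta_{aj}),\qquad c_2=\frac{(\kappa-1)^2}{4(2\kappa-3)}.$$
For exceptional $j$ we only have $|W_{aj}|\le C(\kappa)$.

Let $W$ be the $\mathcal A\times\mathcal A$ block. It equals $-c_2$ on vectors with zero sum and zero last entry. On the complementary plane its determinant is $23c_1c_2-6$, which is negative since $4c_1c_2<1$. Together with $\pi_{-1}(\nu)=0$, this gives (i).

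Let $\xi^j=W^{-1}(W_{aj})_{a}$, so that $(Q^{-1}q_j)_a=a\xi^j_a/j$. For non-exceptional $j$ we have $\xi^j=(t,\dots,t,x)$, where
$$c_1x+6t=1,\qquad x+23c_2t=4c_2.$$
These equations exclude $x=0$. So $1-\sum_a\xi_a^j=(c_1-1)x$ is a nonzero constant, depending only on $\kappa$.

Suppose (ii) fails. Then
$$0=\pi_{-1}(k+\ell)=\sum_j\frac{\ell_j}j\Big(1-\sum_a\xi_a^j\Big).$$
Since $\sum\ell_j/j\neq0$, an exceptional index occurs in $\ell$. The identity then forces $j\ge a_*/C(\kappa)$ for every index of $\ell$. Thus $|Q^{-1}q_j|\le C(\kappa)$ for these indices. After subtracting an element of $\mathcal R$ we have $|k+\ell|\le C(\kappa)\le K$. This contradicts Proposition 3.1(ii). ∎

## 4. The Birkhoff normal form

### 4.1. Statement and proof

A monomial with at most two external factors is *resonant* if its harmonic is in $\mathcal R$, and *non-resonant* otherwise. A resonant monomial involves the external modes through at most one action $I_j$. Let $[P]$ be the sum of the resonant monomials of $P|_{\mu=0}$ which have nonzero harmonic.

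If $\kappa=2$, exactly one of the equations (1.2) has the same $m$ and $G_2$ as ours. Let $G^0$ be its potential. Let $n\ge3$ be the first index with $G_n\ne G_n^0$.

**Proposition 4.1.** *Given a large $R$, let $\mathcal A$ satisfy Proposition 3.1 with $K$ large in terms of $R$ and $G$. There are real regular polynomials $\Phi=\mathrm{id}+O(\eta^2)$ and $\mathcal N=\mathcal Z_\eta+\mathcal V$ with the following properties.*

*(i) $\mathcal N$ consists of resonant monomials. Its part of harmonic zero is $\mathcal Z_\eta=\mathcal Z+O(\eta^2)$, modulo products of two external actions. The rest is*
$$\mathcal V=\begin{cases}\eta^{2n-4}\Big(\frac{G_n-G_n^0}m\big[\int w^{2n}\big]+O(\eta^2)\Big),&\kappa=2,\\[4pt] \frac{G_\kappa}m\big[\int w^{2\kappa}\big]+O(\eta^2),&\kappa\ge3.\end{cases}$$

*(ii) Let $X^\natural$ be the vector field of $H_0+\varepsilon\mathcal N$. On bounded sets of vectors supported by $\mathcal A$, the quantities*
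$$H\circ\Phi-H_0-\varepsilon\mathcal N,\qquad \Phi^*\Omega-\Omega,\qquad D\Phi\,X^\natural-X\circ\Phi$$
*are $O(\eta^R)$. The same holds for the full differential of the last one, in the matrix norm and with the convention of Section 2.2.*

*Proof. Step 1: removing the non-resonant monomials.* We work with formal series in $\eta^2$, up to a finite order. All degrees are bounded independently of $\mathcal A$, and we take $K$ larger than these degrees.

The non-resonant part of a term $\varepsilon\eta^{2i}P$ is removed by a Lie transform. Its generator is obtained by dividing the coefficients by $\mathrm i(\pi_1+\frac\mu2\pi_{-1})$. If $\pi_1\neq0$, we expand the quotient in $\mu$. If $\pi_1=0$, then $\pi_{-1}\ne0$ by Proposition 3.1(ii).

All but finitely many harmonics with $\pi_1=0$ have the form $k'\pm(\mathbf e_j-\mathbf e_{j+d})$, where $k'\in\mathbb Z^{\mathcal A}\setminus\mathcal R$ and $d$ is bounded. For them $\pi_{-1}\to\pi_{-1}(k')\neq0$ as $j\to\infty$. So the generator is regular, and has order $\varepsilon\eta^{2i}/\mu\le\eta^{2i+2}$. By induction we bring $H$ to the form
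$$H_0+\varepsilon(\mathcal N+P^{\ge3}),\tag{4.1}$$
where $P^{\ge3}$ is at least cubic in the external modes. This gives (i) for $\kappa\ge3$.

*Step 2: the integrable equation.* Let $\kappa=2$, so that $\eta^2=\mu$ and $\varepsilon=\mu^2$. First take $G=G^0$. Put $\partial_\pm=\partial_t\pm\partial_x$ and $\mathcal U=\mu w^2/2+F$. The equation is $\partial_+\partial_-w=-\mathcal U'(w)$, and $\mathcal U'''=c_0\mu\,\mathcal U'$ with $c_0=24G_2/m$. Differentiation gives
$$\partial_-\Big((\partial_+^2w)^2+\frac{c_0\mu}4(\partial_+w)^4\Big)+\partial_+\Big(\mathcal U''(w)(\partial_+w)^2\Big)=0 .$$
So the integral of the sum of the two brackets is conserved. On odd functions it has the form $8\sum j^3I_j+O(\mu)$. Let $\mathcal Q=\sum\mu^i\mathcal Q_i$ be this integral in the coordinates (4.1). Its coefficients are unbounded, but each coefficient of the Poisson brackets below is a finite sum.

The integral $\mathcal Q$ has no non-resonant monomials, to the order considered. Indeed, suppose they first appear at order $\mu^i$. Commutation with (4.1) shows that their coefficients, multiplied by $\pi_1+\frac\mu2\pi_{-1}$, are $O(\mu^{i+2})$. This is impossible.

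So $\mathcal N=\sum\mu^i\mathcal N_i$ commutes with the resonant part of $\mathcal Q$, modulo products of two external actions. Here $\mathcal N_0=\mathcal Z$. For $0\ne\nu\in\mathcal R$, Lemma 3.2 shows that $\langle\nu,\nabla\mathcal Z\rangle$ is a nonconstant affine function of $(I_a)_{a\in\mathcal A}$.

Suppose that $\mathcal N_0,\dots,\mathcal N_{l-1}$ depend only on the actions. Then, successively, so do the resonant parts of $\mathcal Q_0,\dots,\mathcal Q_{l-1}$. At order $l$, the terms of harmonic $\nu$ give Poincaré's relation
$$\langle\nu,\nabla\mathcal Z\rangle\,\mathcal Q_{l,\nu}=8\pi_3(\nu)\,\mathcal N_{l,\nu}.$$
By Proposition 3.1(iii), $\mathcal N_{l,\nu}$ is divisible by $\langle\nu,\nabla\mathcal Z\rangle$. The quotient is regular, since division acts by one fixed linear map on the coefficient of each external action. The quotient is also resonant, so it commutes with $H_0$. It therefore generates a Lie transform of order $\mu^l$ which removes $\mathcal N_{l,\nu}$ and preserves the form (4.1). We do this for $l=1,\dots,n-2$.

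*Step 3: the given equation.* Apply the transformation of Step 2 to $H$. The result differs from that of Step 2 by
$$\mu^n\,\frac{G_n-G^0_n}m\int w^{2n}+O(\mu^{n+1}).$$
Now repeat Step 1. The new generators are $O(\mu^{n-1})$, so the resonant terms of order $\mu^n$ do not change. This gives (i) for $\kappa=2$.

*Step 4: truncation.* Cut the transformation and the normal form at order $R$. The conjugacy identities hold up to that order. The unbounded operator $\mathsf D$ carries no power of $\eta$, so it does not enter the remainders. These consist of finitely many regular terms and the tail of a convergent Taylor series. Finally, the vector field of $P^{\ge3}$ and its differential vanish at vectors supported by $\mathcal A$. This proves (ii). ∎

### 4.2. The double resonance

Choose $I^0\in(0,\infty)^{\mathcal A}$ so that the numbers $E_a=aI_a^0$ satisfy
$$\sum_a\nu_{i,a}\,a^{-3}(E_a-E_0)=0,\qquad i=1,2.\tag{4.2}$$
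Here $E_0=1/(8C_0)$ if $\kappa=2$, and $E_0=0$ otherwise. By Lemma 3.2 and the implicit function theorem in $I_{a_0},I_{b_2}$, the equations $\langle\nu_i,\nabla\mathcal Z_\eta(I^*)\rangle=0$ have a solution of the following form.

- If $\kappa=2$, then $I^*=I^0+O(\eta^2)$. We put $\delta=\eta^{n-2}$.
- If $\kappa\ge3$, then $I^*_{a_*}=I^0_{a_*}$, and $I_a^*=\eta I_a^0+O(\eta^2)$ for the other six modes. We put $\delta=\eta^{3/2}$.

Define $z=\iota(y,\vartheta)$ by
$$z_a^\pm=\sqrt{I_a^*+\delta y_a}\;e^{\pm\mathrm i\vartheta_a}\quad(a\in\mathcal A),\qquad z_j^\pm=0\quad(j\notin\mathcal A).$$
The angles $\varphi_i=\langle\nu_i,\vartheta\rangle$ and $\theta=(\vartheta_a)_{a\ne b_0,a_2}\in\mathbb T^5$ are coordinates on $\mathbb T^{\mathcal A}$. Adding a vector of $\mathbb R^5$ to a point will mean shifting $\theta$ at fixed $y,\varphi$. Put
$$\omega_j=j+\frac\mu{2j}+\varepsilon\,\partial_{I_j}\mathcal Z_\eta(I^*),\qquad \omega=(\omega_a)_{a\in\mathcal A}.$$
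Since $\langle\nu_i,\omega\rangle=0$, the vector $\omega$ is such a shift.

On the image of $\iota$, the field $X^\natural$ reads
$$\dot\vartheta=\omega+\varepsilon\delta\,\partial_yh,\qquad \dot y=-\varepsilon\delta\,\partial_\vartheta h.$$
Its linearisation on the external modes is diagonal, with entries $\mathrm i\sigma(\omega_j+\varepsilon\delta\beta_j)$. Taylor's formula gives
$$h(y,\varphi)=\tfrac12\langle Qy,y\rangle+V(\varphi)+O(\eta^{1/2}),\qquad \beta_j(y,\varphi)=\langle q_j,y\rangle+O(\eta^{1/2}).\tag{4.3}$$
These estimates are uniform in $j$ and on bounded complex sets, and $\beta_j$ is holomorphic at $j=\infty$.

For $\kappa=2$, the potential $V$ is a nonzero multiple of $[\int w^{2n}]$ at $I^0$. For $\kappa\ge3$, it is a nonzero multiple of the part of $[\int w^{2\kappa}]$ of degree six in the first six modes. The parts of higher degree are $O(\eta^4)=O(\delta^2\eta)$ at $I^*$.

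## 5. A transversal homoclinic orbit

In this section $t$ is the time of the Hamiltonian $h$.

**Proposition 5.1.** *Let $E>0$ and let $M$ be large. There is a solution $I^0$ of (4.2) with $\sum E_a=E/m$ such that, for small $\eta$, the system $h$ has the following solutions. They are real holomorphic in $\xi=(v,\varpi)\in\mathbb C\times\mathbb C^5$ near a real point $\xi_*$ with $v_*>0$.*

*(i) Solutions $\Pi(t)=\Pi^0(vt;\xi)+\varpi t$, and Floquet solutions $e^{\pm\lambda t}\Xi_\pm(vt)$ of the variational equation along them. Here $\lambda>0$ and $\Pi^0,\Xi_\pm$ are $2\pi$-periodic. The vectors $(\Pi^0)'$, $\partial_\theta$, $\partial_\xi\Pi^0$, $\Xi_\pm$ form a basis. The value of the integral $\langle\omega,y\rangle$ on $\Pi$ has nonzero differential in $\xi$.*

*(ii) A solution $\Gamma(t)$ which is exponentially asymptotic to $\Pi(t)$ as $t\to-\infty$, and to $\Pi(t-\Delta_0)+\Delta$ as $t\to+\infty$, for some $\Delta_0(\xi),\Delta(\xi)$. Along $\Gamma$ the angle $\varphi_1$ makes one turn.*

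*(iii) Solutions $\Upsilon_\pm$ of the variational equation along $\Gamma$ such that $e^{\mp\lambda t}\Upsilon_\pm(t)$ is exponentially asymptotic to $\Xi_\pm(vt)$ at $-\infty$, and to $d_\pm\Xi_\pm(v(t-\Delta_0))$ at $+\infty$. Here $d_\pm\ne0$.*

*All bounds are uniform in $\eta$ and locally uniform in $I^0_{a_*}$. They hold when $|\operatorname{Im}t|$ and $(1+|t|)|\operatorname{Im}\xi|$ are smaller than a fixed constant.*

*Proof.* Take
$$E_{a_1}=E_{b_1}=\frac E{4m},\qquad E_{b_0}=s_1^2,\qquad E_{a_2}=s_2^2,\qquad 0<s_2\ll s_1\ll1.$$
The ratios of the first six modes tend to $1$ as $M\to\infty$, and $\pi_0(\nu_i)=0$. So (4.2) gives values $E_{a_0},E_{b_2}$ close to $E/(8m)$. The remaining energy is positive, and we assign it to $a_*$.

The coefficients of $[\int w^{2i}]$ on $\mathcal A$ are nonnegative for $2i\le K$. To see this, write $\sin jx=\frac12\sum_\sigma e^{\mathrm i\sigma(jx-\pi/2)}$. A choice of signs which survives the integration defines a vector $k$ with $\pi_1(k)=0$. Then $k\in\mathcal R$, so its phase $(-\mathrm i)^{\pi_0(k)}$ equals $1$.

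The harmonic $r_1\nu_1+r_2\nu_2$ carries the factor $s_1^{|r_1|}s_2^{|r_2|}$. Hence
$$V=s_1V_1(\varphi_1)+s_2V_2(\varphi_1,\varphi_2)+O(s_2^2),\qquad V_i=C_i\cos\varphi_i+O(s_1),\quad C_i\neq0 .$$

Consider first $h_0=\frac12\langle Qy,y\rangle+V$. By Lemma 3.2, the matrix $\mathsf G_{ij}=\langle Q\nu_i,\nu_j\rangle$ is definite, and $\mathsf g=\mathsf G_{12}/\mathsf G_{11}\ne0$. Reducing by the shifts of $\theta$, we get
$$\ddot\varphi=-\mathsf G\nabla V(\varphi).$$
For $s_2=0$, the angle $\varphi_1$ is a pendulum and $\psi=\varphi_2-\mathsf g\varphi_1$ rotates with constant speed $v$. Put $\varphi_1$ at the saddle and take $\langle Q\nu_1,y\rangle=0$. The resulting solutions have frequency vector $Qy$. They satisfy (i), because $Q$ is invertible and $(a)_{a\in\mathcal A}$ is not parallel to $Q\nu_1$.

On an energy level, with $\psi$ as time, the reduced system is a periodically forced pendulum. By the Poincaré–Melnikov theorem [HM2], its separatrices intersect transversally for small $s_2\ne0$ if
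$$\psi_0\mapsto\int_{\mathbb R}\dot\phi(t)\,\big((\partial_1+\mathsf g\partial_2)V_2\big)\big(\phi(t),\ \psi_0+vt+\mathsf g\phi(t)\big)\,dt$$
has a simple zero. Here $\phi$ is the unperturbed separatrix.

Rescale time by $\sqrt{s_1}$ and let $s_1\to0$. This function converges in $C^1$ to a nonzero multiple of
$$\operatorname{Im}\Big(e^{\mathrm i\psi_0}\int_{\mathbb R}\dot\phi\,e^{\mathrm i\mathsf g\phi}e^{\mathrm ivt}\,dt\Big).$$
The integral is the Fourier transform of a nonzero, exponentially decaying function. It is analytic in $v$, and so is nonzero for some $v>0$. Fix this $v$, then a small $s_1$, and then a small $s_2$.

The reduced periodic orbits are hyperbolic on their energy levels. So they persist, with (i) and the transversal intersection, when $h_0$ is replaced by $h$. The analytic stable manifold theorem with parameters gives (ii) and the complex estimates.

Let $\Upsilon_+$ be tangent to the strong unstable fibre. If $d_+$ were zero, $\Upsilon_+$ would not grow exponentially at $+\infty$. It is tangent to the level of the energy and of the momenta, so its reduction would be tangent to the stable manifold. This contradicts transversality. The same argument in reversed time gives $\Upsilon_-$. ∎

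## PART III. A KAM THEOREM FOR WORDS

## 6. Alphabets

### 6.1. Approximate solutions and their frames

In this part we use only Section 2. The parameter is $p=(\tau,\alpha)\in\mathbb C\times\mathbb C^5$, with the maximum norm. For a function $U(s,\theta,p)$, $\theta\in\mathbb T^5$, put
$$\partial=\partial_s+\alpha\cdot\partial_\theta,\qquad \mathcal E(U)=\partial U-\tau X(U),\qquad \mathcal L_U=\partial-\tau DX(U).$$
If $\mathcal E(U)=0$, then $z(\tau s)=U(s,\theta+\alpha s,p)$ solves (1.3).

Write $\theta_0=s$, $D_0=-\tau\partial_\tau-\alpha\cdot\partial_\alpha$, and $D_i=\partial_{\alpha_i}$ for $1\le i\le5$. Differentiating $\mathcal E$ gives
$$\mathcal L_U\partial_{\theta_i}U=\partial_{\theta_i}\mathcal E,\qquad \mathcal L_UD_iU+\partial_{\theta_i}U=(D_i+\delta_{i0})\mathcal E,\qquad 0\le i\le5.\tag{6.1}$$

Divide the fourteen indices $(a,\sigma)$, $a\in\mathcal A$, into six *angle*, six *action* and two *hyperbolic* indices. Angle and action indices are called *neutral*. A matrix $B(p)$ is *in normal form* if:

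- it sends the $i$-th action basis vector to the $i$-th angle basis vector;
- it annihilates the angle basis vectors;
- $B\mathbf e_\gamma=\Lambda_\gamma\mathbf e_\gamma$ for all other $\gamma$.

We put $\Lambda_\gamma=0$ for neutral $\gamma$.

A *frame* for $U$ is a pair of matrix functions $S,S^\sharp$ such that the angle and action columns of $S$ are $\partial_{\theta_i}U$ and $D_iU$. The *defect* of $(U,S,S^\sharp,B)$, at radius $J$, is the supremum of
$$\|\mathcal E(U)\|,\qquad |\mathcal L_US+SB|_J,\qquad |1-SS^\sharp|_J .$$

**Definition 6.1.** An *alphabet of scale $Z$* consists of numbers $4\le T\le Z$, $0<r\le1$, $b\le\sqrt Z$, a real centre $p_*$ with $|p_*|\le Z$ and $\tau_*\ge1$, a matrix $B$ in normal form, and a finite set $\mathcal W$ of *letters* $(U_w,S_w,S_w^\sharp)$. A letter is a real map with a frame. All these objects are holomorphic on
$$-1<\operatorname{Re}s<T+1,\qquad|\operatorname{Im}s|,\ |\operatorname{Im}\theta|<r,\qquad|p-p_*|<Z^{-2},$$
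and satisfy the following conditions.

1. $U_w,S_w,S_w^\sharp$ have width $\le b$, and $|S_w|_Z,\ |S_w^\sharp|_Z,\ |B-\mathrm i\tau\mathsf D|_Z\le Z$.
2. The defects at radius $Z$ are at most $Z^{-A}$.
3. For all $w,w'$ and $|\operatorname{Re}s|<1$, the letter $w$ at $s+T$ differs from the letter $w'$ at $s$ by at most $Z^{-A}$.

Here $A$ is an absolute constant, fixed in Section 8.

### 6.2. Hypotheses and statement

Let $\mathfrak e_w(p)=H(U_w(0,0,p))$. A triple $(k,\gamma,\gamma')$ with $k\in\mathbb Z^5$ is *trivial* if $k=0$ and either $\gamma=\gamma'$ or both indices are neutral. For a number $\varkappa>0$ we make four assumptions.

**A1 (size).** $\|U_w\|\le\rho-1$.

**A2 (transversality).** For each non-trivial triple, let $f=\mathrm i\langle k,\alpha\rangle+\Lambda_\gamma-\Lambda_{\gamma'}$. Either $|\operatorname{Re}f|\ge\varkappa$ for all real $p$, or there is a unit vector $\mathfrak z$ with $|\partial_{\mathfrak z}\operatorname{Im}f|\ge\varkappa$ for all real $p$.

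**A3 (twist).** There is a matrix $\mathfrak t(p)$ with $\|\mathfrak t^{-1}\|\le1/\varkappa$ such that, for each $w$, the mean of $\big(\Omega(\partial_{\theta_i}U_w,D_jU_w)\big)_{i,j}$ over $[0,T]\times\mathbb T^5$ is within $\varkappa/4$ of $\mathfrak t$.

**A4 (energy).** There is $\mathfrak g\in\mathbb R^6$ with $\varkappa\le|\mathfrak g|\le1$ and $|\nabla\mathfrak e_w-\mathfrak g|\le\varkappa/100$ for real $p$. Here the norm is Euclidean.

**Theorem 6.2.** *Let $\{0,1\}$ be an alphabet of scale $Z_0$ with $\tau_*\ge2$, $T\le Z_0^{1/10}$ and $b\le\log Z_0$. Assume A1–A4 with $\varkappa=Z_0^{-1/10}$, and let $Z_0$ be large in terms of $\rho,r,\mathcal A$.*

*Then for at least half, in measure, of the numbers $E$ with $|E-\mathfrak e_0(p_*)|<|\mathfrak g|Z_0^{-2}/10$, there exist a real parameter $p$ and a bounded set $\mathcal B\subset C^\infty$, contained in $\{\|z\|\le\rho\}$, with the following property.*

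*For arbitrarily large $L$ there are at least $2^{L/2}$ words $w_1\dots w_L$, for each of which there are $\theta\in\mathbb T^5$ and a real solution $z:\mathbb R\to\mathcal B$ of (1.3) such that $H(z)=E$ and*
$$\|z(\tau s)-U_{w_i}(s-(i-1)T,\ \theta+\alpha s,\ p)\|\le Z_0^{-1},\qquad (i-1)T\le s\le iT,\quad 1\le i\le L.$$

In Sections 7, 8 and 9.1 we consider an alphabet of scale $Z\ge Z_0$ which satisfies A1–A4 with the inequalities on the letters and on $B$ weakened by $\varkappa/100$. The number $\varkappa$ stays equal to $Z_0^{-1/10}$. We put
$$Z_+=Z^{200},\qquad n=\lfloor Z_+/T\rfloor,\qquad T_+=nT,\qquad J=Z_+^{2/3}.$$

## 7. Small divisors

We need the divisors
$$\frac{2\pi\mathrm il}{T_+}+\mathrm i\langle k,\alpha\rangle+\Lambda_\gamma-\Lambda_{\gamma'},\qquad |l|\le Z^2T_+,\quad|k|\le Z^2,\quad|j-j'|\le Z.\tag{7.1}$$
We include their extensions to complex $|j|>J$ at fixed $j'-j$. We omit the divisors with $l=0$ and a trivial triple.

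**Lemma 7.1.** *The real cube $|p-p_*|\le Z^{-2}/2$ has a closed subset $\mathcal G$, of relative measure at least $1-1/Z$, with the following property. If $p_+\in\mathcal G$ and $|p-p_+|<4Z_+^{-2}$, then all divisors (7.1) have modulus at least $Z_+^{-2}$.*

*Proof.* Trivial triples with $l\neq0$ cause no difficulty, since $T_+\le Z_+$.

For $j\le J$ there are at most $CZ^{13}Z_+^{5/3}$ divisors. By A2, each of them is smaller than $Z_+^{-11/6}$ only on a set of relative measure $\le Z^3Z_+^{-11/6}$. We remove these sets.

Now let $|j|>J$. If $\sigma\ne\sigma'$, the divisor has modulus at least $1$. The function $\Lambda_{(j,\sigma)}-\mathrm i\sigma\tau j$ is holomorphic in $1/j$ and bounded by $Z$ for $|1/j|<1/Z$. So
$$|\Lambda_{(j+d,\sigma)}-\Lambda_{(j,\sigma)}-\mathrm i\sigma\tau d|\le CZ^3|j|^{-2}\le CZ^3Z_+^{-4/3}.$$
For $\sigma=\sigma'$ it therefore suffices to require
$$|2\pi l/T_++\langle k,\alpha\rangle+\tau d|\ge Z_+^{-7/6},\qquad (l,k,d)\ne0.$$
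These are at most $CZ^{13}Z_+$ conditions, each of which removes relative measure $\le CZ^2Z_+^{-7/6}$. In total we have removed at most $CZ^{16}Z_+^{-1/6}<1/Z$.

Divisors with $|\sigma j-\sigma'j'|>Z^4$ have modulus at least $1$ for all $p$. The others have gradient at most $Z^5$ near $p_+$, by Cauchy's estimate. They vary by $CZ^5Z_+^{-2}\ll Z_+^{-11/6}$ on the stated neighbourhood. ∎

## 8. Homological equations

Fix $p_+\in\mathcal G$ and a word $w_1\dots w_n\in\mathcal W^n$. We now cut $F$ at scale $Z_+$. In this section $O(e)$ means "at most $Z_+^Ce$" with an absolute exponent $C$. Each operation may shrink the strips by $c/Z$, shrink the parameter radius by $cZ_+^{-2}$, and increase the radius $J$ by $CZ$.

### 8.1. Joining the letters

Lemma A.1 gives $T_+$-periodic holomorphic functions $U,S,S^\sharp$ which differ from the letter $w_i$ by $O(Z^{-A})$ near the $i$-th interval. Replace $U$ by its real part. Replace the neutral columns of $S$ by the derivatives of $U$.

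Each $[\mathsf D,S_w]$ has bounded entries, because the defect is finite. So (2.2) applies to $S-S_{w_i}$. By (2.1)–(2.3) and Cauchy's estimate, $(U,S,S^\sharp,B)$ has defect $O(Z^{-A})$. We call it the *joined quadruple*.

### 8.2. One Newton step

**Lemma 8.1.** *Let $(U,S,S^\sharp,B)$ consist of a real $T_+$-periodic map, a periodic frame and a matrix in normal form. Suppose it has width $\le Z^{3/4}$, lies within $Z^{-A/2}$ of the joined quadruple, and has defect at most $e$, where $\exp(-\sqrt Z)\le e\le Z^{-A/2}$.*

*Then a change of size $O(e)$ gives a quadruple of the same kind with defect $O(e^2)$. The width is multiplied by at most $\log^CZ$.*

*Proof.* We cut all right-hand sides at $|l|\le Z^2T_+$, $|k|\le Z^2$ in Fourier space. This costs $O(\exp(-cZ))$. The divisors of the current $B$ are at least $Z_+^{-2}/2$, by Lemma 7.1.

*The first equation.* We solve
$$(\partial-B)v=-S^\sharp\mathcal E(U)+\zeta,$$
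where $\zeta=\zeta(p)$ has only action components $\zeta_0,\dots,\zeta_5$. The system is triangular. The only zero divisors belong to the means of the neutral components. We choose $\zeta$ to cancel the means in the action equations. We choose the means of the action components of $v$ to cancel the means in the angle equations. Thus $v,\zeta=O(e)$, and
$$\mathcal L_U(Sv)=(\mathcal L_US+SB)v+S(\partial-B)v=-\mathcal E(U)+\sum\zeta_iD_iU+O(e^2).$$
Let $U'$ be the real part of $U+Sv$, and replace $\zeta$ by its real part. By (2.3),
$$\mathcal E(U')=\sum\zeta_iD_iU+O(e^2).$$
Apply (2.4) to $U'$ with $\partial'=\partial_{\theta_i}$. We get
$$\sum_j\zeta_j\operatorname{mean}\Omega(\partial_{\theta_i}U,D_jU)=O(e^2).$$
Up to $O(Z^{-A/2})$, this matrix is an average of the matrices in A3. So it is within $\varkappa/2$ of $\mathfrak t$. Hence $\zeta=O(e^2)$ and $\mathcal E(U')=O(e^2)$.

*The second equation.* Let $S_1$ be $S$ with its neutral columns replaced by the derivatives of $U'$. Then
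$$\mathcal F:=\mathcal L_{U'}S_1+S_1B=O(e).$$
By (6.1), the neutral columns of $\mathcal F$ are $O(e^2)$. For each non-neutral $\gamma$ we solve
$$(\partial-B+\Lambda_\gamma)Y_\gamma+\Lambda_\gamma'\mathbf e_\gamma=-(S^\sharp\mathcal F)_\gamma .$$
The number $\Lambda_\gamma'(p)$ absorbs the mean of the diagonal entry. All other divisors occur in (7.1), including those for complex $j$.

Let $Y$ have the columns $Y_\gamma$, with zero neutral columns. Let $B'=\operatorname{diag}\Lambda'_\gamma$, with zero neutral entries. Both matrices are $O(e)$. The matrix $S_2=S_1(1+Y)$ has the same neutral columns as $S_1$, and
$$\mathcal L_{U'}S_2+S_2(B+B')=\mathcal F(1+Y)+S_1\big(\partial Y-BY+YB+B'+YB'\big)=O(e^2).$$

*The approximate inverse.* Put $S_2^\sharp=S^\sharp(2-S_2S^\sharp)$. Then
$$1-S_2S_2^\sharp=(1-S_2S^\sharp)^2=O(e^2).$$

Solving the equations does not increase widths. We used a bounded number of products and of substitutions into $X_1$ and $DX_1$, which gives the bound on the width. ∎

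Now fix $A$ large in terms of the absolute exponents above. Starting from the joined quadruple, each step replaces $e$ by at most $e^{3/2}$. After a bounded number of steps the defect is at most $Z_+^{-A-1}$.

The resulting *corrected word* has width $\le b\log^CZ$. It lies within $Z^{-A/2}$ of the letters from which it was made, and its matrix lies within $Z^{-A/2}$ of $B$. These estimates hold at radius $2J$, on the strips of width $r-1/(2Z)$, and for $|p-p_+|<2Z_+^{-2}$.

## 9. Proof of the KAM theorem

### 9.1. The basic step

**Proposition 9.1.** *For each $p_+\in\mathcal G$, some of the corrected words form an alphabet $\mathcal W_+\subset\mathcal W^n$ of scale $Z_+$, with centre $p_+$, length $T_+$ and strip width $r-1/Z$, such that*
$$\log|\mathcal W_+|\ge n\log|\mathcal W|-Z_+^{3/4}.\tag{9.1}$$
*The inequalities in A1–A4 deteriorate by at most $1/Z$.*

*Proof.* A corrected word is described by at most $CZJ$ scalar functions, each bounded by $2Z$. These are the components of $U$, the entries of $S$, $S^\sharp$ and $B-\mathrm i\tau\mathsf D$ with $j\le4J$, and the extensions of these entries as functions of $1/j$.

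Apply Lemma A.2 to each function. The words fall into at most
$$\exp(CZ^{14}J)\le\exp(Z_+^{3/4})$$
classes. Two words of one class differ by at most $Z_+^{-A-2}$ in every entry, for $|\operatorname{Re}s|<1$ and on the new domain.

Keep the largest class, and use the matrix $B$ of one of its members for all of them. The defects remain below $Z_+^{-A}$. The words are periodic, so their ends match as Definition 6.1 requires.

The last assertion follows from the closeness $Z^{-A/2}$ and Cauchy's estimate. For A3 we also use that the mean over a word is the average of the means over its letters. ∎

### 9.2. Choice of the parameters

Call the interval $|E-\mathfrak e_w(p_*)|<|\mathfrak g|Z^{-2}/10$ the *shadow* of an alphabet, where $w$ is one chosen letter. The functions $\mathfrak e_w$ of different letters agree up to $Z^{1-A}$, because the ends match.

By Fubini's theorem there is a segment parallel to $\mathfrak g$, of length $Z^{-2}/2$ and with midpoint within $Z^{-2}/100$ of $p_*$, on which $\mathcal G$ has relative measure at least $1-C/Z$. By A4, the function $\mathfrak e_w$ maps this segment over the shadow, with nearly constant derivative.

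If $p_+\in\mathcal G$, then $\mathfrak e_w(p_+)$ lies in the shadow of the new alphabet centred at $p_+$. So the new shadows cover the old one, except for a fraction $C/Z$. We select finitely many of them which cover with multiplicity at most two. Their total length is at most three times that of the old shadow.

Repeat this for every selected alphabet. The $k$-th generation has scale $Z_k=Z_0^{200^k}$. The hypotheses persist and the strips stay open, since $\sum Z_k^{-1}\le2/Z_0$. The energies which are lost form a fraction at most
$$C\sum_k3^k/Z_k<\tfrac12$$
of the first shadow.

Each remaining $E$ belongs to the shadows of an infinite chain of alphabets $\mathcal W_k$. Their centres converge to a point $p$ which lies in all their domains, and their energies $\mathfrak e_w(p)$ converge to $E$.

### 9.3. Passing to the limit

Let $T_k,b_k$ be the length and the width of $\mathcal W_k$, with $T_0=T$. By (9.1),
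$$\frac{\log|\mathcal W_k|}{T_k}\ge\frac{\log2}{T}-2\sum_{i\ge1}Z_i^{-1/4}\ge\frac{\log2}{2T}.\tag{9.2}$$
For $k'>k$, consider the letters of $\mathcal W_k$ which occur as blocks in some letter of $\mathcal W_{k'}$. These sets decrease with $k'$, so they stabilise at a set $\mathcal W_k^\infty$. For large $k'$ we have
$$|\mathcal W_{k'}|\le|\mathcal W_k^\infty|^{T_{k'}/T_k}.$$
So (9.2) also holds for $\mathcal W_k^\infty$. Thus $\mathcal W_k^\infty$ contains at least $2^{L/2}$ binary words of length $L=T_k/T$.

Since $\log b_k=O(k^2)$, the series $\sum_kb_{k+1}^lZ_k^{-A/2}$ converges for every $l$. So all letters of the chain take values in one closed bounded set $\mathcal B\subset C^\infty$, contained in $\{\|z\|\le\rho\}$.

Fix a word of $\mathcal W_k^\infty$. For each $k'>k$ choose a letter $U$ of $\mathcal W_{k'}$ which contains it, starting at a time $s_{k'}\in[0,T_{k'}]$. Consider the curves
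$$s\mapsto U\big(s+s_{k'},\ \alpha(s+s_{k'}),\ p\big).$$
They are defined on $\mathbb R$, lie in $\mathcal B$, and solve $z'=\tau X(z)$ up to an error $CZ_{k'}^{-A}$. Their energy at $s=0$ differs from $H(U(0,0,p))$ by at most $Z_{k'}^{2-A}$.

By the Arzelà–Ascoli theorem, a subsequence converges to a solution of (1.3) with energy $E$. We may assume that $\alpha s_{k'}\to\theta$ in $\mathbb T^5$. The distance from this solution to the initial letters is at most $\sum Z_k^{-A/2}\le1/Z_0$. This proves Theorem 6.2. ∎

## PART IV. SMALL AMPLITUDE CHAOTIC SOLUTIONS

## 10. Proofs of Theorems 1.1 and 1.2

We take $Z_0=\eta^{-C}$ with $C$ large. All negative powers of $\eta$ below have exponents depending only on $\kappa$ and on the index $n$ of Section 4, so $C$ depends only on these. Then we choose, in this order, $R\gg AC$, $K$, the set $\mathcal A$, the actions $I^0$ and $\rho$. Finally we let $N\to\infty$.

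### 10.1. The two letters

Let $L_0=\lfloor\log^2\eta\rfloor$. In the notation of Proposition 5.1, put
$$\mathsf T(\xi)=\Delta_0+\frac{2\pi(2L_0+1)}v,\qquad T=\mathsf T(\xi_*),\qquad \hat\tau=\frac{\mathsf T}T,\qquad\hat\alpha=\frac{\varpi(\mathsf T-\Delta_0)+\Delta}T .$$
On a fixed complex neighbourhood of $\xi_*$ we have
$$(\hat\tau,\hat\alpha)=\frac{v_*}v(1,\varpi)+O(1/L_0).$$
So $(\hat\tau,\hat\alpha)$ are local coordinates. We use them on the polydisc of radius $L_0^{-3}$ about the image of $\xi_*$. Define $p=(\tau,\alpha)$ by the linear change
$$\tau=\frac{\hat\tau}{\varepsilon\delta},\qquad\alpha=\hat\alpha+\tau\omega,$$
and let $p_*$ correspond to $\xi_*$.

For $w=0,1$ let $t_w=-2\pi(L_0+w)/v$ and
$$x_w(s)=\Gamma(t_w+\hat\tau s)-\varpi t_w-\hat\alpha s,\qquad U_w=\Phi\big(\iota(x_w(s)+\theta)\big).$$
The map $\iota(x_w(s)+\theta)$ solves $\partial z=\tau X^\natural(z)$ exactly. For $|\operatorname{Re}s|<1$, both $x_w(s)$ and $x_w(s+T)$ equal
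$$\Pi^0(v\hat\tau s)+(\varpi\hat\tau-\hat\alpha)s+O(e^{-cL_0}).\tag{10.1}$$
The error is smaller than any power of $\eta$.

For the frame we take the fourteen vectors
$$\partial_{\theta_i}(x_w+\theta),\qquad D_ix_w,\qquad d_\pm^{-s/T}e^{\mp\lambda t}\Upsilon_\pm(t)\Big|_{t=t_w+\hat\tau s}.\tag{10.2}$$
The hyperbolic exponents are $\Lambda_\pm=\pm\lambda\hat\tau+T^{-1}\log d_\pm$, with any fixed branch of the logarithm. At an external index $(j,\sigma)$ we take the scalar factor and the exponent
$$\exp\Big(\mathrm i\sigma\hat\tau\int_0^s\big(\beta_j(x_w(s'))-\bar\beta_j\big)\,ds'\Big),\qquad \Lambda_{(j,\sigma)}=\mathrm i\sigma(\tau\omega_j+\hat\tau\bar\beta_j).\tag{10.3}$$
Here $\bar\beta_j$ is the mean of $\beta_j(x_0)$ over $[0,T]$. The mean for $x_1$ is the same up to $O(e^{-cL_0})$, because the two orbit segments differ only by moving one period from one end to the other.

Let $S_w^0$ be the block diagonal matrix formed by $D\iota$ applied to (10.2) and by the factors (10.3). It conjugates the linearisation of $X^\natural$ exactly to $B$. We put $S_w=D\Phi\,S_w^0$.

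The vectors (10.2) are $O(L_0^C)$. At $s=0$ they form a uniformly nondegenerate basis, by (10.1) and Proposition 5.1(i). By Liouville's formula their determinant stays bounded below, since $\Lambda_++\Lambda_-=O(1/T)$.

The factors (10.3) have modulus one for real arguments. They and their inverses stay bounded on the complex domain, including $|j|>Z_0$. So $S_w^0$ and its inverse are bounded by a fixed power of $1/\eta$. We obtain $S_w^\sharp$ from $(S_w^0)^{-1}$ and a finite Neumann sum for $(D\Phi)^{-1}$.

Proposition 4.1(ii) bounds the defects. The ends match by (10.1) and Proposition 5.1(iii). The widths do not depend on $\eta$, and $T=O(L_0)$. So we have an alphabet of scale $Z_0$, with a fixed strip width $r$.

### 10.2. Verification of the hypotheses

*Hypothesis A1* holds for a fixed large $\rho$.

*Hypothesis A2.* For real $p$ the external exponents are imaginary. So if $\gamma\ne\gamma'$ and one of them is hyperbolic, then $|\operatorname{Re}f|\ge\lambda/2$. In the other cases
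$$\operatorname{Im}f=\langle k,\alpha\rangle+\sum_j\ell_j(\tau\omega_j+\hat\tau\bar\beta_j),\qquad|\ell|\le2,\quad(k,\ell)\neq0,$$
where we regard $k$ as an element of $\mathbb Z^{\mathcal A}$.

Average the equation for $\vartheta$ over a letter and use (4.3). This gives
$$\hat\tau\bar\beta_j=\text{const}+\langle Q^{-1}q_j,\hat\alpha\rangle+O(\eta^{1/2}).$$
By Cauchy's estimate,
$$\nabla_\alpha\operatorname{Im}f=\Big(k+\sum\ell_jQ^{-1}q_j\Big)\Big|_{\mathcal R^\perp}+o(1),\tag{10.4}$$
uniformly in $k,\ell$. This settles the cases where $\ell=0$ or $|k|\ge C(\mathcal A)$.

For bounded $k$, differentiation in the direction of $p_*$ gives
$$\tau_*^{-1}\,p_*\cdot\nabla_p\operatorname{Im}f=\pi_1(k+\ell)+\tfrac\mu2\pi_{-1}(k+\ell)+o(\mu),\tag{10.5}$$
and $|p_*|$ is comparable to $\tau_*$. This settles the case $\pi_1(k+\ell)\ne0$.

Suppose $\pi_1(k+\ell)=0$ and $\ell$ has a very large index. Then $\ell=\mathbf e_j-\mathbf e_{j'}$ with both indices large, and $k\ne0$. So (10.4) applies.

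Finitely many pairs $(k,\ell)$ remain. For each of them, Lemma 3.2(ii) shows that the main term of (10.4) or of (10.5) is nonzero. Thus A2 holds with the lower bound $c\mu\ge\varkappa$.

*Hypothesis A3.* Up to $O(\eta^{R-C})$, the pull-back of $\Omega$ by $\Phi\circ\iota$ is a constant multiple of $\delta\,dy\wedge d\vartheta$. The variational flow preserves this form. The six angle vectors in (10.2) are skew-orthogonal to each other, since $h$ does not depend on $\theta$. They are skew-orthogonal to $\Upsilon_\pm$, since each of $\Upsilon_\pm$ decays at one end.

So their pairings with the action vectors do not depend on $s$. These pairings form an invertible matrix, because (10.2) is a basis. By (10.1) the matrix is the same for both letters, up to $O(e^{-cL_0})$. This gives A3 with $\|\mathfrak t^{-1}\|\le C/\delta$.

*Hypothesis A4.* We have
$$\mathfrak e_w=\text{const}+\delta\langle\omega,y\rangle+O(\varepsilon\delta^2).$$
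By Proposition 5.1(i), the gradient of this function in $(\hat\tau,\hat\alpha)$ is comparable to $\delta$. So $\mathfrak g=\nabla_p\mathfrak e_0(p_*)$ satisfies $c\varepsilon\delta^2\le|\mathfrak g|\le C\delta$. The gradient varies by at most $1/Z_0$ on $|p-p_*|<Z_0^{-2}$.

### 10.3. Entropy

Apply Theorem 6.2 and fix one of the energies which it provides. Let $\mathcal K$ be the set of initial values of all real solutions $\mathbb R\to\overline{\mathcal B}$ with this energy. It is invariant and compact in $C^\infty$. The flow on it is continuous, by local well-posedness.

Along $\Gamma$ the angle $\varphi_1$ makes exactly one turn. So at some bounded time $t$, its values at $t$ and at $t-2\pi/v$ differ modulo $2\pi$ by a fixed amount. Shifts of $\theta$ do not change $\varphi_1$, and $\Phi$ is bi-Lipschitz on bounded sets. Hence there is $s_0\in[0,T]$ such that
$$\|U_0(s_0,\theta,p)-U_1(s_0,\theta',p)\|\ge c\eta^{1/2}>3/Z_0\qquad\text{for all }\theta,\theta'\in\mathbb T^5 .$$
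The solutions attached to two different words of length $L$ are therefore $1/Z_0$ apart at some time in $[0,\tau TL]$. Thus
$$h_{\rm top}(\mathcal K)\ge\frac{\log2}{2\tau T}>0 .$$
The functions $u=\eta w(Nt,Nx)$ form a chaotic set for (1.1), on which $\sup|u|\le\eta\rho$. This proves Theorem 1.1. ∎

### 10.4. Energy levels

Let $\kappa=2$, and fix $\epsilon_0>0$ and $E>0$. With $I^0$ as in Proposition 5.1,
$$\mathfrak e_0(p_*)=\sum_a aI_a^0+O(\eta)=E/m+O(\eta).$$
The construction depends continuously on $I^0_{a_*}$, which does not enter (4.2). After changing this action by $O(\eta)$, we have $m\,\mathfrak e_0(p_*)=E$ exactly.

Let $\mathcal X$ be the set of positive energies whose level contains no chaotic set with $\sup|u|<\epsilon_0$. Let $N\to\infty$. Theorem 6.2 and Section 10.3 give arbitrarily short intervals, centred at $E$, in which $\mathcal X$ has relative outer measure at most $1/2$.

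So no $E>0$ is a point of outer density one for $\mathcal X$. By Lebesgue's density theorem, $\mathcal X$ is a null set. Taking $\epsilon_0=1,\frac12,\frac13,\dots$ proves Theorem 1.2. ∎

## Appendix A. Two lemmas on holomorphic functions

**Lemma A.1 (joining).** *Let $f_1,\dots,f_n$ be holomorphic on $\{-1<\operatorname{Re}s<T+1,\ |\operatorname{Im}s|<r\}$, with values in a Banach space, where $T\ge4$ and $r\le1$. Suppose that $|f_{i+1}(s)-f_i(s+T)|\le e$ for $|\operatorname{Re}s|<1$, where $f_{n+1}=f_1$.*

*For $0<d<r$ there is an $nT$-periodic holomorphic function $f$ on $|\operatorname{Im}s|<r-d$ such that*
$$|f(s+(i-1)T)-f_i(s)|\le Cne/d,\qquad-\tfrac12<\operatorname{Re}s<T+\tfrac12 .$$
*The construction preserves holomorphic dependence on parameters.*

*Proof.* Let $\tilde f$ be the periodic function made of the pieces $f_i$. Let $g_i(s)=f_{i+1}(s-iT)-f_i(s-(i-1)T)$ be its jump at $\operatorname{Re}s=iT$. Put
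$$f(s)=\tilde f(s)+\sum_{i=1}^n\frac1{2\mathrm i\,nT}\int g_i(s')\cot\frac{\pi(s'-s)}{nT}\,ds',$$
where the $i$-th integral runs upwards along $\operatorname{Re}s'=iT$, $|\operatorname{Im}s'|\le r-d/2$. The jumps cancel by Plemelj's formula. To get the estimate, move each contour to a distance $cd$ from $s$. ∎

**Lemma A.2 (counting).** *Consider functions which are holomorphic and bounded by $2Z$ on*
$$|\operatorname{Re}s|<2,\qquad|\operatorname{Im}s|,|\operatorname{Im}\theta|<r-\tfrac1{2Z},\qquad|p-p_+|<2Z_+^{-2},\qquad|1/j|<\tfrac1{2J}.$$
*For large $Z$ they can be divided into at most $\exp(Z^{13})$ classes, so that two functions of one class differ by at most $Z_+^{-A-2}$ on*
$$|\operatorname{Re}s|\le1,\qquad|\operatorname{Im}s|,|\operatorname{Im}\theta|\le r-\tfrac1Z,\qquad|p-p_+|\le Z_+^{-2},\qquad|1/j|\le\tfrac1{4J}.$$

*Proof.* Cover the second set by $CZ^{12}$ polydiscs whose open doubles lie in the first. On each of them, a Taylor polynomial of degree $C\log Z$ gives the required accuracy. It has $O(\log^{13}Z)$ normalised coefficients, and it suffices to specify $O(\log Z)$ bits of each. ∎

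## References

[Ba] D. Bambusi, Birkhoff normal form for some nonlinear PDEs, *Comm. Math. Phys.* 234 (2003).

[BGGH] P. Baldi, F. Giuliani, M. Guardia, E. Haus, Effective chaos for the Kirchhoff equation on tori, arXiv:2303.00688.

[BGR] J. Bernier, B. Grébert, T. Robert, Infinite dimensional invariant tori for nonlinear Schrödinger equations, arXiv:2412.11845.

[BK] A. Bobenko, S. Kuksin, The nonlinear Klein–Gordon equation on an interval as a perturbed sine-Gordon equation, *Comment. Math. Helv.* 70 (1995).

[Do] P. Dorey, Exact S-matrices, arXiv:hep-th/9810026.

[EGK] L. H. Eliasson, B. Grébert, S. Kuksin, KAM for the nonlinear beam equation, *Geom. Funct. Anal.* 26 (2016).

[EK] L. H. Eliasson, S. Kuksin, KAM for the nonlinear Schrödinger equation, *Ann. of Math.* 172 (2010).

[GGMP] F. Giuliani, M. Guardia, P. Martin, S. Pasquali, Chaotic-like transfers of energy in Hamiltonian PDEs, *Comm. Math. Phys.* 384 (2021).

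[Gr] C. Grillenberger, Constructions of strictly ergodic systems I, *Z. Wahrsch. Verw. Gebiete* 25 (1973).

[HM1] P. Holmes, J. Marsden, A partial differential equation with infinitely many periodic orbits: chaotic oscillations of a forced beam, *Arch. Rational Mech. Anal.* 76 (1981).

[HM2] P. Holmes, J. Marsden, Horseshoes in perturbations of Hamiltonian systems with two degrees of freedom, *Comm. Math. Phys.* 82 (1982).

[K] S. Kuksin, *Nearly Integrable Infinite-Dimensional Hamiltonian Systems*, Lecture Notes in Math. 1556, Springer, 1993.

[L] S. Lang, *Fundamentals of Diophantine Geometry*, Springer, 1983.

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, KAM theory without action-angle variables, *Nonlinearity* 18 (2005).

[P] J. Pöschel, Quasi-periodic solutions for a nonlinear wave equation, *Comment. Math. Helv.* 71 (1996).

[W] C. E. Wayne, Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory, *Comm. Math. Phys.* 127 (1990).

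[ZS] A. Zhiber, A. Shabat, Klein–Gordon equations with a nontrivial group, *Dokl. Akad. Nauk SSSR* 247 (1979).
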